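\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ret}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The orbit problem for Markoff-type cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm which decides whether two points of a Markoff-type cubic surface lie in the same orbit of the group generated by the three Vieta involutions. The coordinates may lie in any number field, or in any finitely generated field; the known algorithms treat coordinates in $\ZZ$. More generally, we show that the group elements which carry a given point into a given curve form a finite union of double cosets, and we compute this union. It follows that Nielsen equivalence up to conjugacy is decidable for irreducible pairs in $\SL(2,\overline{\QQ})$, and that the Skolem problem is decidable for every element of the group.
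\end{abstract}

\maketitle

\section{Introduction and statement of results}\label{s:intro}

Let $K$ be a field and $a=(a_1,a_2,a_3,a_4)\in K^4$. The Markoff-type cubic surface $S=S_a$ is the affine surface
\begin{equation}\label{eq:S}
x_1^2+x_2^2+x_3^2-x_1x_2x_3=a_1x_1+a_2x_2+a_3x_3+a_4 .
\end{equation}
For $\{i,j,k\}=\{1,2,3\}$, the Vieta involution $s_i$ fixes $x_j,x_k$ and replaces $x_i$ by the other root $x_jx_k+a_i-x_i$ of \eqref{eq:S}. This defines an action on $S$ of
$$\Gamma=\langle s_1,s_2,s_3\mid s_1^2=s_2^2=s_3^2=1\rangle .$$
The \emph{orbit problem} asks for an algorithm which decides, given $a$ and two points $P,Q\in S(K)$, whether $Q\in\Gamma P$. In this paper we solve it for all finitely generated fields. We do so by computing the following sets.

\begin{defn}(Return sets)
The \emph{return set} of a point $P\in S(K)$ to a Zariski closed subset $V\subseteq S$ is
$$\Ret(P,V)=\{\gamma\in\Gamma\mid \gamma P\in V\}.$$
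The stabilizer $\Ret(P,\{P\})$ is denoted by $\Gamma_P$.
\end{defn}

We show that the orbit problem is decidable (Theorem \ref{thm:orbit}); describe and compute all return sets (Theorem \ref{thm:return}); bound the heights of the points through which one has to search (Theorem \ref{thm:height}); and apply this to pairs of matrices and to subgroups of $\Gamma$ (Corollaries \ref{cor:nielsen} and \ref{cor:skolem}).

When $a_1=a_2=a_3=0$, the surface $S$ is a relative $\SL(2)$ character variety of the one-holed torus, and the orbit problem concerns Nielsen equivalence of pairs of matrices. For general complex $a$, it is a relative character variety of the four-holed sphere. The words of even length then act as the pure mapping class group, and also as the monodromy of the sixth Painlev\'e equation; see \cite{CL}.

For integer points the problem is handled by descent, which goes back to Markoff. Ghosh and Sarnak \cite{GS} constructed explicit fundamental sets when $a_1=a_2=a_3=0$, and Whang \cite{Wh1} extended descent to the $\SL(2)$ character varieties of all compact orientable surfaces. The result closest to ours is due to Shin \cite{Shin}, who proved that the orbit problem is decidable for integer points of the four-holed sphere varieties with integer boundary traces.

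These arguments use the discreteness of $\ZZ$ in $\mathbb R$. Over $\ZZ[1/2]$ or $\ZZ[\sqrt2]$, an involution which makes a point smaller at one place may make it larger at another, and there can be infinitely many orbits (Silverman \cite{Sil}, Baragar \cite{Bar}). Ghosh, Meiri and Sarnak \cite[\S1]{GMS} put forward the study of descent over such rings in connection with commutators in $\SL(2)$. Two classes of complex points are well understood: those satisfying Bowditch's conditions, on which the action is proper \cite{Bow,TWZ1,MPT}, and those with finite orbit \cite{LT}. An algebraic point need not belong to either class, and we know of no earlier algorithm for the orbit problem even over the two rings just mentioned. For finitely generated groups of polynomial automorphisms in general there is none, since Mihailova's theorem \cite{Mih} already rules it out for linear groups.

Here are the precise statements. The way in which a field is given as input is explained in \S\ref{ss:fields}.

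\begin{thm}\label{thm:orbit}{\rm(The orbit problem)}
There is an algorithm which, given a finitely generated field $K$, a parameter $a\in K^4$ and points $P,Q\in S_a(K)$, decides whether $Q\in\Gamma P$, and if so finds $\gamma\in\Gamma$ with $\gamma P=Q$. For $K=\QQ$ the decision can be made in polynomial space.
\end{thm}

No assumption is made on the characteristic, on the singularities of $S$, or on the orbit of $P$. The first assertion is the case $V=\{Q\}$ of the next theorem. By a \emph{twist} we mean a conjugate in $\Gamma$ of $(s_js_k)^d$, where $j\ne k$ and $d\geq0$. In particular, the identity is a twist.

\begin{thm}\label{thm:return}{\rm(Return sets)}
Let $K$ be a finitely generated field, $a\in K^4$, $P\in S_a(K)$, and let $V\subsetneq S_a$ be a closed subset defined over $K$. Then $\Gamma_P$ is finitely generated, and
\begin{equation}\label{eq:cosets}
\Ret(P,V)=\bigcup_{l=1}^{m}\,\langle\tau_l\rangle\,\gamma_l\,\Gamma_P
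\end{equation}
for some $m\geq 0$, twists $\tau_l$ and elements $\gamma_l\in\Gamma$. There is an algorithm which computes the $\tau_l$, the $\gamma_l$ and generators of $\Gamma_P$ from $K$, $a$, $P$ and $V$.
\end{thm}

Any point and closed set are defined over a finitely generated field, so \eqref{eq:cosets} holds over every field. It is an effective theorem of Mordell--Lang type for the non-abelian group $\Gamma$. For integer points it may be compared with Whang's effective description of the integer points on curves in character varieties \cite{Wh2}.

Both sides of the double cosets matter, even for $a=0$. If $P=(3,3,3)$ and $V$ is the curve $x_1=3$, the return set is $\langle s_2,s_3\rangle$. If $\omega=(3+\sqrt{-3})/2$, the point $(\omega,\bar\omega,\omega)$ is fixed by $(s_3s_2s_1)^2$, which is not a twist.

What replaces descent is the following bound. Call an element of $\Gamma$ \emph{alternating} if it is a word in at most two of the $s_i$, and let $h$ be the absolute logarithmic height.

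\begin{thm}\label{thm:height}{\rm(Heights between two points of an orbit)}
Let $K$ be a number field, $a\in K^4$, $P\in S_a(K)$ and $Q=\gamma P$. Let $p$ be any coordinate of $P$ and $q$ any coordinate of $Q$. Then the reduced word for $\gamma$ can be cut into alternating pieces, $\gamma=\delta_{k+1}\delta_k\cdots\delta_1$, in such a way that
$$h(\delta_l\cdots\delta_1P)\le 4\,h(a_1,a_2,a_3,a_4,p,q)+7\log3\qquad(1\le l\le k).$$
\end{thm}

The bound is independent of the length of $\gamma$. At a single complex place it rests on the connectedness of the set of simple curves of small trace. This was discovered by Bowditch \cite{Bow} for $a=0$, and extended by Tan, Wong and Zhang \cite{TWZ1} and by Maloni, Palesi and Tan \cite{MPT}. In \cite[\S6]{TWZ2} it is combined with the vertex relation to bound traces along a path, for characters whose simple traces form a discrete subset of $\CC$. Our observation is that the positions at which such a bound holds can be read off from the word $\gamma$ alone. They are therefore the same for every absolute value of $K$, and the local bounds can be added up.

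We state two applications. Recall that an element of a free group is \emph{primitive} if it belongs to a basis.

\begin{cor}\label{cor:nielsen}{\rm(Pairs of matrices)}
Let $A,B\in\SL(2,\overline{\QQ})$ with $\tr[A,B]\neq2$. Each of the following questions is decidable.
\begin{enumerate}
\item[(i)] Is $(A,B)$ Nielsen equivalent to a conjugate of a given pair $(A',B')$ in $\SL(2,\overline{\QQ})$?
\item[(ii)] Does some primitive word in $A,B$ have a given trace?
\item[(iii)] Does some primitive word in $A,B$ have finite order?
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:skolem}{\rm(Subgroups and the Skolem problem)}
Let $K,a,P,V$ be as in Theorem \ref{thm:return}.
\begin{enumerate}
\item[(i)] Given a finitely generated subgroup or submonoid $H$ of $\Gamma$, one can decide whether $HP$ meets $V$.
\item[(ii)] Given $g\in\Gamma$, the set $\{n\geq0\mid g^nP\in V\}$ is the union of a finite set and finitely many arithmetic progressions, and it can be computed.
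\end{enumerate}
\end{cor}

Part (i) applies in particular to the Painlev\'e VI monodromy group. In characteristic zero, the shape of the set in (ii) is a case of Bell's generalization \cite{Bell} of the Skolem--Mahler--Lech theorem, whose $p$-adic proof does not compute the set.

We close with the limits of these results. We do not decide whether $S$ has a point over a given ring, which is what the commutator problem of \cite{GMS} requires. In Corollary \ref{cor:nielsen}(i) we do not remove the conjugation, as that leads to membership problems in subgroups of $\SL(2,\overline{\QQ})$. In higher genus we have no result on the orbit problem, and return sets cannot be computed there, for a simple reason.

\begin{prop}\label{prop:genus}
Let $\Sigma_{g,1}$ be the surface of genus $g$ with one boundary component. For $g$ large there is a representation $\rho:\pi_1(\Sigma_{g,1})\to\SL(2,\ZZ)$ for which no algorithm decides whether the mapping class group orbit of the character of $\rho$ meets a given closed subset, defined over $\QQ$, of the character variety.
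\end{prop}

The plan of the paper is the following. Notation is fixed in \S\ref{s:notation}, and \S\ref{s:basic} contains the lemmas on which everything else depends. Theorem \ref{thm:height} is proved in \S\ref{s:height}, and Theorems \ref{thm:orbit} and \ref{thm:return} in \S\ref{s:main}. The corollaries and Proposition \ref{prop:genus} are proved in \S\ref{s:cor}.

\section{Notation and definitions}\label{s:notation}

\subsection{Finitely generated fields}\label{ss:fields}
Let $\mathcal O$ be $\ZZ[u_1,\dots,u_m]$ or $\FF_p[u_1,\dots,u_m]$, where $m\geq0$, and let $F$ be its field of fractions. Every finitely generated field $K$ is a finite separable extension $F(\theta)$ of such an $F$. We take $K$ to be given by the minimal polynomial of $\theta$. There are algorithms for factoring polynomials over $K$ and over its finite extensions \cite[Chapter 19]{FJ}, and hence for finding roots.

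\subsection{Closed subsets}
A closed subset of $S$ is given by a finite list of polynomials over $K$. The surface $S$ is geometrically irreducible. Indeed, a linear factor of \eqref{eq:S} would be proportional to some $x_i-c$, whereas the term $x_j^2$ survives the substitution $x_i=c$. So a proper closed subset has dimension at most one.

\subsection{Absolute values and heights}
Let $M_K$ consist of all non-archimedean absolute values on $K$, together with the absolute values $|\sigma(\cdot)|$ for all embeddings $\sigma:K\to\CC$. For $v\in M_K$ put $\eps_v=3$ if $v$ is archimedean and $\eps_v=1$ otherwise, so that
$$|x+y+z|_v\le\eps_v\max(|x|_v,|y|_v,|z|_v).$$
For a finite set or tuple $E$ of elements of $K$, put
$$\|E\|_v=\max\big(\{1\}\cup\{|e|_v\mid e\in E\}\big).$$
When $K$ is a number field,
$$h(E)=\sum_v\frac{[K_v:\QQ_v]}{[K:\QQ]}\log\|E\|_v ,$$
where $v$ runs over the extensions to $K$ of the standard absolute values of $\QQ$.

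\subsection{Words and dihedral subgroups}
A word in $s_1,s_2,s_3$ is \emph{reduced} if consecutive letters are different. Each $\gamma\in\Gamma$ is represented by a unique reduced word, whose length is denoted by $|\gamma|$. For $\{i,j,k\}=\{1,2,3\}$ with $j<k$, put
$$t_i=s_ks_j,\qquad D_i=\langle s_j,s_k\rangle=\langle t_i\rangle\cup\langle t_i\rangle s_j .$$
The group $D_i$ fixes the coordinate $x_i$. The alternating elements are those of $D_1\cup D_2\cup D_3$.

\subsection{The tree and its regions}
Let $\mathcal T$ be the trivalent tree with vertex set $\Gamma$ in which $\gamma$ is joined to $s_i\gamma$ by an edge labelled $i$. The distance from $\gamma$ to $u\gamma$ is $|u|$. A \emph{region of index $i$} is a bi-infinite line in $\mathcal T$ with vertex set $D_i\gamma$. A vertex lies on three regions, one of each index. An edge labelled $i$ lies on two regions, whose indices are different from $i$.

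\subsection{The Markoff map of a point}
Fix $P\in S(K)$ and attach the point $\gamma P$ to the vertex $\gamma$. The $i$-th coordinate is constant along a region of index $i$, and we call it the \emph{value} of that region. The assignment of values to regions is the Markoff map of $P$, in the terminology of \cite{Bow}. Suppose that an edge labelled $k$ lies on regions with values $x,y$, and let $z,z'$ be the values of the third regions at its two ends. Then
\begin{equation}\label{eq:edge}
z+z'=xy+a_k .
\end{equation}

\subsection{Pivots and switches}\label{ss:pivots}
Let $\gamma=s_{i_n}\cdots s_{i_1}$ be reduced. The path from $1$ to $\gamma$ has vertices $\gamma_m=s_{i_m}\cdots s_{i_1}$ for $0\le m\le n$, and edges $e_m=[\gamma_{m-1},\gamma_m]$ labelled $i_m$.

For $1\le m\le n-1$, the \emph{pivot} at $\gamma_m$ is the region containing both $e_m$ and $e_{m+1}$. Its index is the one different from $i_m$ and $i_{m+1}$. An integer $m$ with $2\le m\le n-1$ is a \emph{switch} if $i_{m-1}\ne i_{m+1}$. In that case the pivots at $\gamma_{m-1}$ and $\gamma_m$ are the two regions on which $e_m$ lies. These notions depend only on the word.

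\section{Basic results}\label{s:basic}

The proofs use a local statement about small regions (Lemmas \ref{lem:separate} and \ref{lem:vertex}), a form of Northcott's theorem (Lemma \ref{lem:finite}), the solution of the problem for dihedral subgroups (Lemma \ref{lem:dihedral}), and the fact that points on a curve always have a small region nearby (Lemma \ref{lem:curve}). Throughout, $K$ is finitely generated and $a\in K^4$.

\subsection{Small regions}
Fix $P\in S(K)$ and $v\in M_K$, and drop $v$ from the notation. Fix also a real number $R\geq\eps\|a\|$. A region is \emph{small} if its value has absolute value at most $R$. The next lemma is the connectedness property of \cite{Bow,TWZ1,MPT}; see also \cite[Lemma 3.1]{TWZ2}. We include a proof, since we need it for every absolute value with a uniform threshold.

\begin{lem}\label{lem:separate}{\rm(Separation)}
If two vertices of $\mathcal T$ each lie on a small region, then every edge of the path between them lies on a small region.
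\end{lem}

\begin{proof}
Call an edge \emph{large} if it lies on no small region. For a large edge, in the notation of \eqref{eq:edge},
$$|xy|\le\eps\max(|z|,|z'|,|a_k|)\qquad\text{and}\qquad |xy|>R\geq\eps|a_k| .$$
Since $\min(|x|,|y|)>\eps$, it follows that
$$\max(|z|,|z'|)\geq|xy|/\eps>\max(|x|,|y|).$$
So every large edge has an end at which the third value is greater in absolute value than both $x$ and $y$. Call such an end \emph{dominant}.

Let $\gamma$ be a dominant end of a large edge $e$, with third value $z$. No region through $\gamma$ is small, so the other two edges at $\gamma$ are large. The vertex $\gamma$ is not a dominant end of either of them, because $|x|,|y|<|z|$. Hence their far ends are dominant.

By induction, no vertex in the component of $\mathcal T\setminus e$ containing $\gamma$ lies on a small region. Thus $e$ cannot separate two vertices which lie on small regions.
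\end{proof}

\begin{lem}\label{lem:vertex}
Let $T\geq\eps\|a\|$. If two coordinates of a point of $S(K)$ have absolute value at most $T$, then the third has absolute value at most $\eps T^2$.
\end{lem}

\begin{proof}
Say $|x_2|,|x_3|\le T$. Then $x_1^2-bx_1+c=0$, where
$$b=x_2x_3+a_1,\qquad c=x_2^2+x_3^2-a_2x_2-a_3x_3-a_4 .$$
If $v$ is non-archimedean, then $|x_1|\le\max(|b|,|c|^{1/2})\le T^2$. If $v$ is archimedean, then $T\geq3$ and $|a_i|\le T/3$. So $|b|\le T^2+T/3$ and $|c|\le3T^2$, which gives $|x_1|\le|b|+|c|^{1/2}\le 2T^2$.
\end{proof}

\subsection{Elements bounded at every absolute value}

\begin{lem}\label{lem:finite}{\rm(Finiteness)}
Given a finite set $E\subset K$, one can compute a finite subset of $K$ containing every $y\in K$ such that $|y|_v\le\|E\|_v$ for all $v\in M_K$.
\end{lem}

\begin{proof}
We may assume that $1\in E$. Let $N=[K:F]$. Choose $q\in\mathcal O\setminus\{0\}$ such that, for each $e\in E$, the characteristic polynomial $\chi_e$ of $qe$ over $F$ has coefficients in $\mathcal O$. Let $y$ be as in the statement, and let
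$$\chi=X^N+c_1X^{N-1}+\dots+c_N$$
be the characteristic polynomial of $qy$.

Take $w\in M_F$ and extend it to $\overline F$. For each $F$-embedding $\sigma:K\to\overline F$, the absolute value $|\sigma(\cdot)|_w$ belongs to $M_K$. Hence the roots of $\chi$ have absolute value at most $\rho_w$, the largest absolute value of a root of one of the $\chi_e$. We use this for three kinds of $w$.

If $w$ comes from a prime element of the unique factorization domain $\mathcal O$, then $\rho_w\le1$. So all $c_k$ lie in $\mathcal O$.

Next let $|\cdot|_w=\exp\deg(\cdot)$, where $\deg$ is total degree. Let $D$ bound the degrees of the coefficients of the $\chi_e$. Then $\rho_w\le\exp D$, so $\deg c_k\le ND$. In positive characteristic this leaves a finite list of possibilities for $\chi$.

In characteristic zero, let $w$ be given by evaluation at a point of the unit torus in $\CC^m$ with algebraically independent coordinates. Let $L$ bound the $\ell^1$-norms of the coefficients of the $\chi_e$, regarded as polynomials in $u_1,\dots,u_m$. Then $\rho_w\le 1+L$, so $|c_k|_w\le2^N(1+L)^N$. These points are dense in the torus. By Cauchy's estimate the same bound holds for the integer coefficients of $c_k$, and again there is a finite list of possibilities for $\chi$.

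The roots in $K$ of the polynomials on the list, divided by $q$, form the required set.
\end{proof}

\subsection{Return sets in a dihedral subgroup}
Along a region the action is affine linear, and we are in the setting of the linear orbit problem of Kannan and Lipton \cite{KL}.

\begin{lem}\label{lem:dihedral}{\rm(Twisting)}
Given $P\in S(K)$, a closed set $V\subseteq S$ defined over $K$, and an index $i$, one can compute $\Ret(P,V)\cap D_i$ as a finite union of cosets $\langle t_i^d\rangle\delta$, with $d\geq0$ and $\delta\in D_i$.
\end{lem}

\begin{proof}
It is enough to show that, for a polynomial $f$ over $K$, the set
$$Z=\{n\in\ZZ\mid f(t_i^nP)=0\}$$
is a computable finite union of single integers and residue classes. For we can then intersect over the equations of $V$, and do the same with $s_jP$ in place of $P$.

Let $x$ be the $i$-th coordinate of $P$. On the plane $x_i=x$ the map $t_i$ is affine, with linear part
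$$\begin{pmatrix}1&0\\x&-1\end{pmatrix}\begin{pmatrix}-1&x\\0&1\end{pmatrix}=\begin{pmatrix}-1&x\\-x&x^2-1\end{pmatrix}.$$
It therefore acts on the vectors $(x_j,x_k,1)$ by a matrix $M$ with eigenvalues $1,\xi,\xi^{-1}$, where $\xi+\xi^{-1}=x^2-2$. The minimal polynomial of $\xi$ over $F$ tells us whether $\xi$ is algebraic over the prime field, and whether it is a root of unity.

{\it Case 1. $\xi$ has finite order $l$.} Then $M^l$ is unipotent. In positive characteristic $M$ has finite order, and $Z$ is found by inspecting one period. In characteristic zero, $f(t_i^{ln+c}P)$ is a polynomial in $n$ for each $0\le c<l$. Either it vanishes identically, or we can list its integer roots.

{\it Case 2. $\xi$ has infinite order.} Then $M$ is diagonalizable, and $f(t_i^nP)=\Phi(\xi^n)$ for a computable Laurent polynomial $\Phi$ over $K(\xi)$. If $\Phi=0$ then $Z=\ZZ$. Otherwise we must solve $\xi^n=\eta$ for each non-zero root $\eta\in K(\xi)$ of $\Phi$, and it suffices to bound $|n|$.

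Suppose that $\xi$ is algebraic over the prime field. Then the characteristic is zero, and $h(\xi)>0$ by Kronecker's theorem. A solution requires $\eta$ to be algebraic, and then $|n|=h(\eta)/h(\xi)$.

Suppose that $\xi$ is transcendental. Its minimal polynomial over $F$ has a non-constant coefficient. This coefficient has a pole for some valuation $w$ of $F$, given by an irreducible polynomial or by the degree. Extend $w$ to $\overline F$, and let $\mu(y)$ be the maximum of $|w(y')|$ over the $F$-conjugates $y'$ of $y$. This rational number is read off from a Newton polygon. We have $\mu(\xi)>0$ and $|n|=\mu(\eta)/\mu(\xi)$.
\end{proof}

\subsection{Points on a curve}
The proof of the next lemma starts from the fact that, at each point at infinity of a curve in $S$, the value of some region stays finite. For character varieties over $\CC$ this fact appears in Whang's work \cite{Wh2}.

\begin{lem}\label{lem:curve}{\rm(A small region near every point of $V$)}
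Given a closed set $V\subsetneq S$ defined over $K$, one can compute an integer $r\geq0$ and a finite set $E_V\subset K$ with the following property. For every $Q\in V(K)$ and every $v\in M_K$ there is $u\in\Gamma$, with $|u|\le r$, such that some coordinate of $uQ$ has absolute value at most $\|E_V\|_v$.
\end{lem}

\begin{proof}
For a given $r$, let $f_1,\dots,f_N\in K[x_1,x_2,x_3]$ be the coordinate functions of all the maps $u$ with $|u|\le r$. Call $G\in K[T_1,\dots,T_N]$ \emph{monic} if one of its monomials has coefficient $1$ and is divisible by all the others. A product of monic polynomials is monic.

\emph{Claim.} For some $r$ there is a monic $G$ such that $G(f_1,\dots,f_N)$ vanishes on $V$.

Taking products, we may assume that $V$ is irreducible over $K$. If $\dim V=0$, take the minimal polynomial of $x_1$ on $V$. So let $V$ be a curve with function field $L$, and consider its generic point as a point of $S(L)$.

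Let $|\cdot|$ be the absolute value of a place of $L/K$. It is discrete, and $\|a\|=1$. We show that some region has value of absolute value at most $1$. Suppose not. At any vertex, order the coordinates so that $1<|x|\le|y|\le|z|$. Equation \eqref{eq:S} gives $|xyz|\le|z|^2$, so $|y|<|z|$. Let $z'$ be the value obtained by applying the involution which changes $z$. The product $zz'$ is the constant term of \eqref{eq:S}, viewed as a quadratic in $z$. Hence
$$|z'|\le|y|^2/|z|<|z| .$$
We can therefore decrease $|xyz|$ indefinitely while keeping it greater than $1$, which contradicts discreteness.

The function $x_1$ has only finitely many poles. It follows that, for $r$ large, $f_1,\dots,f_N$ have no common pole. If some $f_l$ is zero in $L$, take $G=T_l$. Otherwise put $g_l=1/f_l$. The $g_l$ generate the unit ideal of $K[g_1,\dots,g_N]$. For if they did not, Chevalley's extension theorem would give a place of $L/K$ at which they all vanish. Thus $1=\Psi(g_1,\dots,g_N)$ for a polynomial $\Psi$ without constant term. For $d$ large,
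$$G=(T_1\cdots T_N)^d\big(1-\Psi(T_1^{-1},\dots,T_N^{-1})\big)$$
is a monic polynomial with the required property. This proves the claim.

By the Nullstellensatz, after replacing $G$ by a power, $G(f_1,\dots,f_N)$ is a combination of \eqref{eq:S} and the equations of $V$ with polynomial coefficients. Since $K$ is countable, a search through all $r$, all monic $G$ and all such combinations terminates.

Let $c_1,\dots,c_k$ be the coefficients of the non-leading monomials of $G$, and put
$$E_V=\{c_1,\dots,c_k,\,kc_1,\dots,kc_k\}.$$
Suppose that $Q\in V(K)$ and that $|f_l(Q)|_v>\|E_V\|_v$ for all $l$. Divide the equation $G(f_1(Q),\dots,f_N(Q))=0$ by its leading monomial. We obtain $1+\sum c_jm_j=0$, where $|m_j|_v<1/\|E_V\|_v$ for each $j$. By the choice of $E_V$ the sum $\sum c_jm_j$ has absolute value less than $1$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:height}}\label{s:height}

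We prove a more general statement, which is also what Theorem \ref{thm:return} needs. In its hypothesis the element $u$ may depend on $v$. The factorization in the conclusion does not.

\begin{prop}\label{prop:factor}
Let $P\in S(K)$, and let $E\subset K$ be a finite set containing $a_1,\dots,a_4$ and a coordinate of $P$. Let $\gamma\in\Gamma$ and $r\geq0$. Suppose that for each $v\in M_K$ there is $u\in\Gamma$, with $|u|\le r$, such that some coordinate of $u\gamma P$ has absolute value at most $\|E\|_v$. Then the reduced word for $\gamma$ can be cut as
$$\gamma=w\,\delta_{k+1}\delta_k\cdots\delta_1 ,$$
where $k\geq0$, $|w|\le r$, each $\delta_l$ is alternating, and
\begin{equation}\label{eq:bound}
\|\delta_l\cdots\delta_1P\|_v\le\eps_v^{7}\,\|E\|_v^{4}\qquad(1\le l\le k,\ v\in M_K).
\end{equation}
\end{prop}

\begin{proof}
We use the notation of \S\ref{ss:pivots}. If $n\le r$, take $w=\gamma$, $k=0$ and $\delta_1=1$. Otherwise let $m_1<\dots<m_k$ be the switches which are at most $n-r-1$, and put $m_0=0$ and $m_{k+1}=n-r$. Define
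$$\delta_l=s_{i_{m_l}}\cdots s_{i_{m_{l-1}+1}}\quad(1\le l\le k+1),\qquad w=s_{i_n}\cdots s_{i_{n-r+1}} .$$
No switch lies strictly between $m_{l-1}$ and $m_l$, so $\delta_l$ is alternating. Also $\delta_l\cdots\delta_1=\gamma_{m_l}$.

Now fix $v\in M_K$, and define small regions by the threshold $R=\eps_v\|E\|_v$. The vertex $1$ lies on a small region. So does a vertex $u\gamma$ at distance at most $r$ from $\gamma$. The path between these two vertices contains $e_1,\dots,e_{n-r}$. By Lemma \ref{lem:separate}, each of these edges lies on a small region.

Let $1\le m\le n-r-1$. Let $X$ be the pivot at $\gamma_m$, and let $Y$ and $Z$ be the other regions containing $e_m$ and $e_{m+1}$ respectively. Then $X,Y,Z$ are the three regions through $\gamma_m$. Either $X$ is small, or both $Y$ and $Z$ are. In both cases, using Lemma \ref{lem:vertex} in the second, the value of $X$ has absolute value at most $\eps_vR^2$.

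Finally let $m=m_l$ with $1\le l\le k$. The pivots at $\gamma_{m-1}$ and $\gamma_m$ are two different regions through $\gamma_m$, and the bound just obtained applies to both. Lemma \ref{lem:vertex} with $T=\eps_vR^2$ gives
$$\|\gamma_mP\|_v\le\eps_v^3R^4=\eps_v^7\|E\|_v^4 . \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Apply Proposition \ref{prop:factor} with $r=0$ and $E=\{a_1,\dots,a_4,p,q\}$. Take logarithms in \eqref{eq:bound} and sum over the places of $K$ with the weights in the definition of $h$. The archimedean weights add up to $1$, so the factors $\eps_v^7$ contribute $7\log3$.
\end{proof}

\section{Proofs of Theorems \ref{thm:orbit} and \ref{thm:return}}\label{s:main}

\begin{proof}[Proof of Theorem \ref{thm:return}]
Compute $r$ and $E_V$ by Lemma \ref{lem:curve}. Let $E$ consist of $1$, $a_1,\dots,a_4$, the coordinates of $P$ and the elements of $E_V$. The set $E'=\{e^4,\,3^7e^4\mid e\in E\}$ satisfies
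$$\|E'\|_v=\eps_v^7\|E\|_v^4\qquad(v\in M_K).$$
By Lemma \ref{lem:finite} we can compute a finite set $\mathcal B\subset S(K)$ which contains every point $P'\in S(K)$ with $\|P'\|_v\le\eps_v^7\|E\|_v^4$ for all $v$. In particular $P\in\mathcal B$.

We build a finite labelled graph $\mathcal G$ with vertex set $\mathcal B$. For $P',P''\in\mathcal B$ and each index $i$, use Lemma \ref{lem:dihedral} to write
$$\{\delta\in D_i\mid\delta P'=P''\}$$
as a finite union of cosets $\langle t_i^d\rangle\delta$. For each of these cosets, draw an edge from $P'$ to $P''$ labelled $\delta$, and a loop at $P''$ labelled $t_i^d$. An edge traversed backwards carries the inverse label, and labels along a path are multiplied from right to left. The graph has two properties:
\begin{enumerate}
\item[(a)] the label of a path from $P'$ to $P''$ carries $P'$ to $P''$;
\item[(b)] every alternating element which carries $P'\in\mathcal B$ to $P''\in\mathcal B$ is the label of a path from $P'$ to $P''$.
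\end{enumerate}
Let $\mathcal G_0$ be the component of $P$. For each vertex $P'$ of $\mathcal G_0$ choose a path from $P$ to $P'$, and let $\gamma_{P'}$ be its label.

{\it The stabilizer.} If $\gamma\in\Gamma_P$, then Proposition \ref{prop:factor} applies to $\gamma$ with $0$ in place of $r$. It writes $\gamma$ as a product of alternating elements, with all intermediate points in $\mathcal B$. By (b), $\gamma$ is the label of a closed path at $P$. Together with (a), this shows that $\Gamma_P$ is the group of labels of closed paths at $P$. A spanning tree of $\mathcal G_0$ therefore gives a finite generating set.

{\it The return set.} We claim that
\begin{equation}\label{eq:union}
\Ret(P,V)=\bigcup_{P'\in\mathcal G_0}\ \bigcup_{|w|\le r}\ \bigcup_{i=1}^3\ w\,\big(\Ret(P',w^{-1}V)\cap D_i\big)\,\gamma_{P'}\,\Gamma_P .
\end{equation}
Every element of the right side carries $P$ into $V$. Conversely, let $\gamma P\in V$. By Lemma \ref{lem:curve} the hypothesis of Proposition \ref{prop:factor} holds, so $\gamma=w\delta_{k+1}\delta_k\cdots\delta_1$ as stated there. By \eqref{eq:bound} and (b), the point $P'=\delta_k\cdots\delta_1P$ is a vertex of $\mathcal G_0$. Hence $\delta_k\cdots\delta_1\in\gamma_{P'}\Gamma_P$. Moreover $\delta_{k+1}$ lies in some $D_i$ and carries $P'$ into $w^{-1}V$. This proves \eqref{eq:union}.

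By Lemma \ref{lem:dihedral}, each set $\Ret(P',w^{-1}V)\cap D_i$ is a computable finite union of cosets $\langle t_i^d\rangle\delta$. Since
$$w\,\langle t_i^d\rangle\,\delta\,\gamma_{P'}\,\Gamma_P=\langle wt_i^dw^{-1}\rangle\,(w\delta\gamma_{P'})\,\Gamma_P ,$$
equation \eqref{eq:union} has the form \eqref{eq:cosets}, and all its ingredients have been computed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
Apply Theorem \ref{thm:return} with $V=\{Q\}$. Then $Q\in\Gamma P$ exactly when $m>0$, and in that case $\gamma_1P=Q$.

Now let $K=\QQ$. Consider the graph whose vertices are $P$, $Q$ and the points of $S(\QQ)$ satisfying the height bound of Theorem \ref{thm:height}. Two vertices are adjacent if an alternating element carries one to the other. By that theorem, $Q\in\Gamma P$ if and only if $P$ and $Q$ are connected in this graph.

Each vertex can be written down with a number of bits linear in the length of the input. Adjacency reduces to boundedly many questions of the form ``is $M^ny=y'$ for some $n\geq0$?'', where $M$ is the rational matrix in the proof of Lemma \ref{lem:dihedral} or its inverse. Such questions are decidable in polynomial time \cite{KL}. So a path can be guessed one vertex at a time in polynomial space, and Savitch's theorem \cite{Sav} makes this deterministic.
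\end{proof}

\section{Proofs of Corollaries \ref{cor:nielsen} and \ref{cor:skolem} and of Proposition \ref{prop:genus}}\label{s:cor}

\begin{proof}[Proof of Corollary \ref{cor:nielsen}]
Let $K$ be a number field containing all the data. We use two classical facts; see \cite{Gol}. The point $P=(\tr A,\tr B,\tr AB)$ lies on $S_a$ with $a=(0,0,0,\tr[A,B]+2)$. When $\tr[A,B]\ne2$, it determines $(A,B)$ up to conjugacy.

The Nielsen transformations are generated by the moves taking $(A,B)$ to $(A,B^{-1})$, $(B,A)$ and $(A^{-1},AB)$. These act on $P$ as $s_3$, as the exchange of $x_1$ and $x_2$, and as the exchange of $x_2$ and $x_3$. Permutations of the coordinates permute the $s_i$ by conjugation. So the points arising from pairs Nielsen equivalent to $(A,B)$ are exactly the points of $\Gamma P$ and their permutations.

Thus (i) amounts to at most six instances of Theorem \ref{thm:orbit}. Also, the traces of primitive words are exactly the coordinates of the points of $\Gamma P$. So (ii), for the trace $c$, is Theorem \ref{thm:return} with $V$ defined by $(x_1-c)(x_2-c)(x_3-c)=0$.

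For (iii), no primitive word is equal to $\pm I$, since $A$ and $B$ would then commute. Hence a primitive word has finite order if and only if its trace is $\zeta+\zeta^{-1}$ for a root of unity $\zeta\ne\pm1$. Such a $\zeta$ has degree at most $2[K:\QQ]$. We list these roots of unity and apply (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:skolem}]
We use the saturation procedure of Benois \cite{Ben}. Take a finite automaton over the alphabet $\{s_1,s_2,s_3\}$, and let $\Lambda\subseteq\Gamma$ be the set of elements represented by the words it accepts. Whenever a path between two states reads $s_is_i$, add an empty transition between them, and repeat until nothing changes. This process terminates and does not alter $\Lambda$. The new language is closed under cancellation of $s_is_i$. So $\gamma\in\Lambda$ if and only if the new automaton accepts the reduced word for $\gamma$.

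By Theorem \ref{thm:return} we can construct an automaton with $\Lambda=\Ret(P,V)$, and hence one with $\Lambda=H^{-1}\Ret(P,V)$. The set $HP$ meets $V$ if and only if the latter set contains $1$. This proves (i).

Part (ii) is clear if $g$ has finite order. Otherwise its reduced word has the form $ug_0u^{-1}$, where the first and last letters of $g_0$ differ. Then $ug_0^nu^{-1}$ is reduced for all $n\geq1$. Make the saturated automaton for $\Ret(P,V)$ deterministic. The state reached after reading $ug_0^n$ is eventually periodic in $n$, with computable period and preperiod, and it determines whether $g^nP\in V$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:genus}]
The group $\pi_1(\Sigma_{g,1})$ is free on standard generators $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$. Put
$$\rho(\alpha_i)=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\rho(\beta_i)=\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
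For each $i$ there is a Dehn twist which replaces $\beta_i$ by $\beta_i\alpha_i$ and fixes the other generators. We have $\tr\rho(\beta_i\alpha_i^n)=n+2$, and all traces of $\rho$ are integers. So the regular map $(\tr\beta_1,\dots,\tr\beta_g)$ sends the orbit onto $\ZZ^g$.

For $f\in\ZZ[T_1,\dots,T_g]$, the orbit therefore meets the closed set $f(\tr\beta_1,\dots,\tr\beta_g)=0$ if and only if $f$ has an integer zero. For any sufficiently large fixed $g$ this is undecidable \cite{Mat}.
\end{proof}

\end{document}
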